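\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\uLeg}{\widetilde{\mathcal{L}}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\tD}{\widetilde{\Delta}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Existence of contact spectral selectors]{A criterion for the existence of contact spectral selectors and applications}
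\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed contact manifold carries a spectral selector if and only if no contractible loop of contactomorphisms based at the identity meets the discriminant only positively. This condition follows from the strong orderability assumed by Arlove, and it is enough for the contact big fiber theorem. On strongly orderable manifolds, we prove that Arlove's selectors satisfy the triangle inequality and Poincar\'e duality exactly, with no strictness or periodicity assumption. We also find there a fiber that no Hamiltonian diffeomorphism of the symplectization displaces. Finally, we prove that strong orderability holds for all lens spaces, and whenever the symplectization contains a stably non-displaceable compact set.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\xi)$ be a closed, connected, cooriented contact manifold. We write $\Cont(M,\xi)$ for the identity component of its contactomorphism group, with the $C^\infty$-topology, and $\G$ for the universal cover. A contact form $\alpha$ supporting $\xi$ has a Reeb flow, which we view as a one-parameter subgroup $R_t=R^\alpha_t$ of $\G$.

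Following Givental \cite{Giv}, a point $x\in M$ is a \emph{discriminant point} of $\varphi\in\G$ if $\varphi(x)=x$ and $(\varphi^*\alpha)_x=\alpha_x$. This notion does not depend on $\alpha$. Sandon's translated points of $\varphi$ \cite{San13} are the discriminant points of the maps $R_{-u}\varphi$, and the numbers $u$ that occur form the spectrum $\Spec^\alpha(\varphi)$. The spectrum can be empty \cite{Cant1}. An \emph{$\alpha$-spectral selector} is a continuous map $c:\G\to\R$ such that
\[
c(\id)=0\qquad\text{and}\qquad c(\varphi)\in\Spec^\alpha(\varphi)\quad\text{for all }\varphi\in\G .
\]

Selectors have been built from generating functions on lens spaces \cite{AAS}, and from Floer theory under hypotheses on a filling \cite{Cant2,DUZ,CKZ}. Arlove \cite{A24,A25} built them on \emph{strongly orderable} manifolds, that is, when the diagonal $\Delta$ of the contact product lies on no contractible positive loop of Legendrians \cite{Liu}. (Some authors use this term in another sense.) All these hypotheses are sufficient conditions, and \cite{A25} leaves open how they compare.

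In this paper we give a condition that is both necessary and sufficient, and we prove the contact big fiber theorem under it. We then sharpen the algebraic properties obtained in \cite{A25}, and give two criteria for strong orderability.

\subsection{Discriminant orderability and spectral selectors}

The \emph{speed} of a path $(\varphi_t)$ at $(t,x)$ is the number $\alpha(\partial_t\varphi_t(x))$. We write $\varphi\preceq\psi$ if a path in $\G$ with non-negative speed goes from $\varphi$ to $\psi$. The manifold is \emph{orderable} if no contractible loop in $\Cont(M,\xi)$ has everywhere positive speed \cite{EP}.

We call a piecewise smooth path \emph{discriminant-positive} if its speed is positive at every $(t,x)$ such that $x$ is a discriminant point of $\varphi_t$. At a break point we require this of both one-sided speeds. We call $(M,\xi)$ \emph{discriminant orderable} if no contractible loop in $\Cont(M,\xi)$ based at the identity is discriminant-positive.

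\begin{thm}\label{thm:criterion}
The following are equivalent:
\begin{enumerate}[(a)]
\item $(M,\xi)$ is discriminant orderable;
\item an $\alpha$-spectral selector exists for some contact form $\alpha$ supporting $\xi$;
\item an $\alpha$-spectral selector exists for every contact form $\alpha$ supporting $\xi$.
\end{enumerate}
In this case there are $\alpha$-spectral selectors $s^\alpha_\pm$ such that, for all $\varphi,\psi\in\G$:
\begin{enumerate}[1.]
\item every $\alpha$-spectral selector $c$ is non-decreasing, satisfies $c(R_t\varphi)=t+c(\varphi)$, and lies between $s_-^\alpha$ and $s_+^\alpha$;
\item $s_+^\alpha(\varphi)=-s_-^\alpha(\varphi^{-1})$;
\item $s_\pm^\alpha(\psi\varphi\psi^{-1})=s_\pm^{\psi^*\alpha}(\varphi)$, and for $h\in C^\infty(M)$ the number $s_\pm^{e^h\alpha}(\varphi)$ lies between $e^{\min h}s_\pm^\alpha(\varphi)$ and $e^{\max h}s_\pm^\alpha(\varphi)$.
\end{enumerate}
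\end{thm}

Strongly orderable manifolds, lens spaces and the quotients studied in \cite{CKZ} all carry selectors, so they are all discriminant orderable.

\subsection{Algebraic properties in the strongly orderable case}

Arlove's selectors $C_-^\alpha\le C_+^\alpha$ are recalled in Section \ref{sec:prelim}. In \cite[Theorem 1.1]{A25} the triangle inequality and Poincar\'e duality are proved when $\varphi$ is generated by a strict contact isotopy. In \cite[Theorem 1.2]{A25} they are proved up to rounding when the Reeb flow is periodic. Neither restriction is needed.

\begin{thm}\label{thm:algebra}
Let $(M,\xi)$ be strongly orderable. For every $\alpha$ supporting $\xi$ and all $\varphi,\psi\in\G$:
\begin{enumerate}[1.]
\item $C_+^\alpha(\varphi\psi)\le C_+^\alpha(\varphi)+C_+^\alpha(\psi)$ and $C_-^\alpha(\varphi\psi)\ge C_-^\alpha(\varphi)+C_-^\alpha(\psi)$;
\item $C_+^\alpha(\varphi)=-C_-^\alpha(\varphi^{-1})$;
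\item property 3 of Theorem \ref{thm:criterion} holds for $C_\pm^\alpha$.
\end{enumerate}
\end{thm}

This implies the two results just quoted (see Remark \ref{rem:periodic}), and it shows that $\max\{C_+^\alpha,-C_-^\alpha\}$ is a pseudo-norm on $\G$ for every $\alpha$. Exact subadditivity was known for the Floer-theoretic selectors, which require a filling. It was also known for the order selectors of \cite[Theorem 1.2]{AA}, which are not known to be spectral.

\subsection{Contact big fiber theorem}

Let $SM=M\times(0,\infty)$ be the symplectization, with Liouville form $\lambda=s\alpha$. A smooth map $f:M\to\R^N$ is \emph{$\alpha$-involutive} if the contact flows of its components commute with each other and with the Reeb flow. Equivalently, the functions $s,sf_1,\dots,sf_N$ Poisson commute.

\begin{thm}\label{thm:bft}
Let $f:M\to\R^N$ be $\alpha$-involutive.
\begin{enumerate}[1.]
\item Suppose that $(M,\xi)$ is discriminant orderable, or only that some continuous map $c:\G\to\R$ satisfies $c(\varphi)\in\Spec^\alpha(\varphi)$ for all $\varphi$. Then $f$ has a fiber $F$ such that every $\varphi\in\Cont(M,\xi)$ has a point $x\in F$ with $\varphi(x)\in F$ and $(\varphi^*\alpha)_x=\alpha_x$.
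\item Suppose that $(M,\xi)$ is strongly orderable. Then $f$ has a fiber $F$ such that no Hamiltonian diffeomorphism of $SM$ displaces $F\times\{1\}$.
\end{enumerate}
\end{thm}

The big fiber theorem is due to Entov and Polterovich \cite{EnP} in the symplectic case. Contact versions appear in \cite{SUV,DUZ,A25,Zhang}. Part 1 uses no triangle inequality. It is a common generalization of \cite[Theorems 1.4 and 1.6]{A25} and \cite[Theorem 1.4]{DUZ}, each of which rests on a continuous spectral invariant. Part 2 replaces contact isotopies by arbitrary Hamiltonian isotopies of $SM$.

\subsection{Two criteria for strong orderability}

Let $Z_k$ be the zero section of $T^*\T^k$. We call a compact subset $K$ of a symplectic manifold $X$ \emph{stably displaceable} if, for some $k\ge0$, a Hamiltonian diffeomorphism of $X\times T^*\T^k$ displaces $K\times Z_k$. Let $\Delta_k$ be the Legendrian $\Delta\times Z_k$ in the stabilized contact product (see Section \ref{sec:prelim}).

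\begin{thm}\label{thm:stable}
The following are equivalent:
\begin{enumerate}[(a)]
\item some compact subset of $SM$ is not stably displaceable;
\item for every $k\ge0$, the Legendrian $\Delta_k$ lies on no contractible positive loop;
\item for every $\alpha$, every $\alpha$-involutive map has a fiber $F$ such that $F\times\{1\}$ is not stably displaceable in $SM$.
\end{enumerate}
In particular, (a) implies that $(M,\xi)$ is strongly orderable.
\end{thm}

Eliashberg and Polterovich \cite{EP} deduced orderability from stable intersection properties by suspending a positive loop. Theorem \ref{thm:stable} shows that such a property in $SM$, required for tori of all dimensions, already gives strong orderability. It therefore gives translated points for every contactomorphism in $\Cont(M,\xi)$ and every contact form.

The second criterion answers a question left open in \cite[Section 1.2]{A25}.

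\begin{thm}\label{thm:lens}
Let $\Gamma\subset U(n+1)$ be a non-trivial finite group acting freely on $S^{2n+1}$. Then $S^{2n+1}/\Gamma$, with its standard contact structure, is strongly orderable. In particular all lens spaces are strongly orderable.
\end{thm}

Altogether we have the implications
\[
\text{\ref{thm:stable}(a)}\ \Rightarrow\ \text{strongly orderable}\ \Rightarrow\ \text{discriminant orderable}\ \Rightarrow\ \text{orderable}.
\]
We do not know whether any of them is strict. In particular we do not settle the conjecture of Allais and Arlove \cite{AA} that the order selectors of an orderable manifold are spectral, although Remark \ref{rem:conj} reformulates it. We also do not prove a triangle inequality or non-degeneracy for $s_\pm^\alpha$.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes conventions and states the results we quote. Theorems \ref{thm:criterion}, \ref{thm:algebra} and \ref{thm:bft} are proved in Sections \ref{sec:criterion}, \ref{sec:algebra} and \ref{sec:bft}. Sections \ref{sec:stable} and \ref{sec:lens} contain the proofs of Theorems \ref{thm:stable} and \ref{thm:lens}.

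\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonians}
Our convention is $\iota_{X_H}\omega=-dH$, and $\phi_H^t$ is the flow of $X_H$. We write $\overline X$ for $X$ with the opposite symplectic form. Hamiltonian diffeomorphisms need not have compact support. By cutting off, each one agrees on any given compact set with a compactly supported one.

A contactomorphism $\varphi$ lifts to a diffeomorphism $\hat\varphi$ of $SM$ preserving $\lambda$, and $x$ is a discriminant point of $\varphi$ exactly when $\hat\varphi$ fixes $(x,1)$. A contact Hamiltonian $h$ lifts to $sh$. If $\hat\varphi_t$ and $\hat\psi_t$ have Hamiltonians $H_t$ and $K_t$, then $\hat\varphi_t\hat\psi_t$ has Hamiltonian $H_t+K_t\circ\hat\varphi_t^{-1}$, and $\hat\varphi_t^{-1}$ has Hamiltonian $-H_t\circ\hat\varphi_t$.

The relation $\preceq$ is bi-invariant. If $\theta\in\G$ is generated by a contact Hamiltonian bounded by $C$ in absolute value, then
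\begin{equation}\label{eq:bounded}
R_{-C}\preceq\theta\preceq R_C .
\end{equation}
For every $C>0$, the elements satisfying \eqref{eq:bounded} form a neighborhood of $\id$.

\subsection{Legendrian selectors}
Let $\Lambda$ be a closed connected Legendrian in a contact manifold with a complete contact form $\beta$. Let $\uLeg(\Lambda)$ be the universal cover of its isotopy class, with base point $\tL$. It carries the relation $\preceq$ given by non-negative Legendrian isotopies, which contact isotopies preserve. It is called \emph{orderable} if this relation is a partial order. By \cite[Proposition 4.7]{CN}, this holds exactly when the isotopy class contains no contractible positive loop.

For $\tL'\in\uLeg(\Lambda)$ lying over $\Lambda'$, put
\[
\ell_+(\tL')=\inf\{t: \tL'\preceq R^\beta_t\tL\},\qquad \ell_-(\tL')=\sup\{t: R^\beta_t\tL\preceq\tL'\},
\]
and $\Spec(\Lambda')=\{u:\Lambda'\cap R_u^\beta\Lambda\neq\emptyset\}$.

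\begin{prop}[{\cite[Theorem 1.1]{AA}}]\label{prop:AA}
If $\uLeg(\Lambda)$ is orderable, the maps $\ell_\pm$ are real-valued and non-decreasing. Moreover $\ell_\pm(\tL)=0$, $\ell_\pm(R^\beta_t\tL')=t+\ell_\pm(\tL')$ and $\ell_\pm(\tL')\in\Spec(\Lambda')$.
\end{prop}

If a Legendrian isotopy $(\tL_t)_{t\in[0,1]}$ has speed at most $C$ in absolute value, then monotonicity along $R^\beta_{\pm Ct}\tL_t$ gives
\begin{equation}\label{eq:lip}
|\ell_+(\tL_1)-\ell_+(\tL_0)|\le C .
\end{equation}

The closed set $\Spec(\Lambda')$ is nowhere dense. Indeed, near a point of $\Lambda'\cap R^\beta_u\Lambda$ take coordinates with $\beta=dz-p\,dq$ and $R_u^\beta\Lambda=\{z=p=0\}$. Nearby Reeb chords end at critical points of $z|_{\Lambda'}$ and have length $u+z$, so Sard's theorem applies.

\begin{lem}\label{lem:loop}
If $\uLeg(\Lambda)$ is not orderable, there is a smooth compactly supported family of contactomorphisms $\Phi_{\sigma,\tau}$, with $(\sigma,\tau)\in[0,1]\times\R/\Z$, such that $\Phi_{0,\tau}=\id$ and $\beta(\partial_\tau\Phi_{1,\tau}(x))>0$ for all $\tau$ and all $x\in\Lambda$.
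\end{lem}

\begin{proof}
Take a smooth homotopy $\Lambda_{\sigma,\tau}$ from the constant loop $\Lambda$ to a positive loop. Extend its Hamiltonian in the $\sigma$-direction to a compactly supported function on the ambient manifold, smoothly in $(\sigma,\tau)$. Integrating in $\sigma$ gives $\Phi_{\sigma,\tau}$ with $\Phi_{\sigma,\tau}(\Lambda)=\Lambda_{\sigma,\tau}$.
\end{proof}

\subsection{The contact product}
For $k\ge0$ let $X_k=SM\times T^*\T^k$, with primitive $\lambda_k=\lambda+p\,dw$. Put
\[
G_k=X_k\times M,\qquad \beta=\alpha-\lambda_k,\qquad \Delta_k=\{((x,1,z),x): x\in M,\ z\in Z_k\}.
\]
The Reeb flow of $\beta$ is $R^\alpha$ acting on the last factor. The symplectization of $G_k$ is $\overline{X_k}\times SM$, and the cone over $\Delta_k$ is $\{((y,z),y):y\in SM,\ z\in Z_k\}$. In particular the contact manifold $G_k$ and its Legendrian $\Delta_k$ do not depend on $\alpha$.

The contact product of \cite{A25} is $G_0$, with $\Delta=\Delta_0$, and strong orderability means that $\uLeg(\Delta)$ is orderable. The graph of $\hat\varphi$ is the cone over a Legendrian of $G_0$. This defines a non-decreasing map $\gr:\G\to\uLeg(\Delta)$ with $\gr(R_t)=R^\beta_t\tD$. Arlove's selectors are
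\[
C_\pm^\alpha(\varphi)=\ell_\pm(\gr(\varphi)).
\]
Since $\Spec^\alpha(\varphi)$ is the spectrum of the graph, it is closed and nowhere dense.

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We first show that continuity and spectrality force a local form of monotonicity. The proof is a bifurcation diagram argument, of the kind used for action selectors since \cite{Vit}.

\begin{lem}\label{lem:cross}
Let $c:\G\to\R$ be continuous, with $c(\varphi)\in\Spec^\alpha(\varphi)$ for all $\varphi$, and let $I$ be an open interval. Let $(\varphi_t)_{t\in[0,1]}$ be a piecewise smooth path whose speed is positive at every $(t,x)$ such that $x$ is a discriminant point of $R_{-u}\varphi_t$ for some $u\in I$. Then, for $u\in I$, the inequality $c(\varphi_0)\ge u$ implies $c(\varphi_1)\ge u$.
\end{lem}

\begin{proof}
We may treat each smooth piece separately. If the conclusion fails, there are $u'<u''$ in $I$ with $c(\varphi_1)<u'<u''<c(\varphi_0)$.

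Choose functions $h_1,\dots,h_r$ on $M$ whose $1$-jets span at every point. Let $g_a\in\G$ be generated by $\sum a_ih_i$, and put $\psi_t=g_a\varphi_t$. For small $a\in\R^r$, the map $a\mapsto\hat g_a(y)$ is a submersion for every $y\in SM$. By parametric transversality, for almost every small $a$ the set
\[
\mathcal C=\{(t,u,x)\in(0,1)\times(u',u'')\times M:\ \hat\psi_t(x,1)=(R_ux,1)\}
\]
is a smooth curve. We take $a$ so small that $c(\psi_1)<u'<u''<c(\psi_0)$. By compactness we may also assume that the speed $v$ of $(\psi_t)$ is positive on $\mathcal C$.

Pulling back $\lambda$ by the two sides of the defining equation gives $\alpha+v\,dt=\alpha+du$ on $\mathcal C$, that is, $du=v\,dt$. Let $u_0\in(u',u'')$ be a regular value of $u|_{\mathcal C}$. Near each point of $\mathcal C$ with $u=u_0$, the coordinate $u$ is then an increasing function of $t$ along $\mathcal C$.

Let $t_0\in(0,1)$ be the last time with $c(\psi_{t_0})=u_0$, and let $t_j$ decrease to $t_0$. Then $c(\psi_{t_j})<u_0$. For large $j$, spectrality gives points $(t_j,c(\psi_{t_j}),x_j)\in\mathcal C$. A subsequence converges to some $(t_0,u_0,x)\in\mathcal C$. Along it we get $c(\psi_{t_j})>u_0$ for large $j$, a contradiction.
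\end{proof}

\begin{cor}\label{cor:monotone}
A map $c$ as in Lemma \ref{lem:cross} satisfies $c(R_t\varphi)=t+c(\varphi)$ and is non-decreasing. Hence $|c(\theta\varphi)-c(\varphi)|\le C$ whenever $\theta$ satisfies \eqref{eq:bounded}.
\end{cor}

\begin{proof}
The continuous function $t\mapsto c(R_t\varphi)-t$ takes values in the nowhere dense set $\Spec^\alpha(\varphi)$, so it is constant. If $(\varphi_t)$ is non-negative, then $(R_{\varepsilon t}\varphi_t)$ is positive for $\varepsilon>0$. Lemma \ref{lem:cross} with $I=\R$ gives $c(\varphi_0)\le\varepsilon+c(\varphi_1)$.
\end{proof}

Let $Q\subset\G$ be the set of endpoints of discriminant-positive paths starting at $\id$. It is invariant under conjugation, does not depend on $\alpha$, and contains $R_t$ for $t>0$. Discriminant orderability means that $\id\notin Q$.

\begin{lem}\label{lem:Q}
Let $\varphi\in Q$. Then:
\begin{enumerate}[1.]
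\item $R_{-\varepsilon}\varphi\in Q$ for all small $\varepsilon>0$;
\item $\psi\in Q$ whenever $\varphi\preceq\psi$;
\item $\psi\in Q$ whenever a path without discriminant points joins $\varphi$ to $\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\varphi_t)_{t\in[0,1]}$ be discriminant-positive from $\id$ to $\varphi$. By compactness there is $\delta>0$ such that its speed exceeds $\delta$ at all discriminant points of $R_{-u}\varphi_t$ with $|u|<\delta$. So $(R_{-\varepsilon t}\varphi_t)$ is discriminant-positive for $\varepsilon<\delta$, which proves 1. If $(\psi_t)$ is a non-negative path from $\varphi$ to $\psi$, then $(R_{-\varepsilon(1-t)}\psi_t)$ is a positive path from $R_{-\varepsilon}\varphi$ to $\psi$. Concatenation now gives 2, and it also gives 3.
\end{proof}

The next lemma will be used again in Section \ref{sec:algebra}.

\begin{lem}\label{lem:natural}
Let $P\subset\G$ be invariant under conjugation, and suppose that $\varphi\in P$ and $\varphi\preceq\psi$ imply $\psi\in P$. Suppose that $q^\alpha(\varphi)=\sup\{t:R^\alpha_{-t}\varphi\in P\}$ is finite for all $\alpha$ and $\varphi$. Then $q^\alpha$ and $\varphi\mapsto-q^\alpha(\varphi^{-1})$ have property 3 of Theorem \ref{thm:criterion}.
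\end{lem}

\begin{proof}
It suffices to treat $q^\alpha$. The first identity follows from $\psi^{-1}R^\alpha_t\psi=R_t^{\psi^*\alpha}$. Put $m=e^{\min h}$ and $m'=e^{\max h}$. The Reeb flow of $e^h\alpha$ has $\alpha$-Hamiltonian $e^{-h}$, so
\[
R^\alpha_{-\max(t/m,\,t/m')}\preceq R_{-t}^{e^h\alpha}\preceq R^\alpha_{-\min(t/m,\,t/m')} .
\]
Write $q=q^\alpha(\varphi)$. Then $R_{-t}^{e^h\alpha}\varphi$ belongs to $P$ for $t<\min(mq,m'q)$, and does not belong to $P$ for $t>\max(mq,m'q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The implication (c)$\Rightarrow$(b) is trivial.

Assume (b), and let $c$ be an $\alpha$-spectral selector. A discriminant-positive path satisfies the hypothesis of Lemma \ref{lem:cross} for some interval $I=(-\delta,\delta)$. Since $c(\id)=0$, we get $c\ge0$ on $Q$. Lemma \ref{lem:Q}(1) and Corollary \ref{cor:monotone} improve this to
\begin{equation}\label{eq:positive}
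c>0\quad\text{on }Q .
\end{equation}
Hence $\id\notin Q$, which is (a).

Assume (a), fix any $\alpha$, and define
\[
s_-^\alpha(\varphi)=\sup\{t:R_{-t}\varphi\in Q\},\qquad s_+^\alpha(\varphi)=-s_-^\alpha(\varphi^{-1}).
\]
By Lemma \ref{lem:Q}(2), the map $s_-^\alpha$ is non-decreasing, and $R_t\in Q$ exactly when $t>0$. Thus $s_-^\alpha(\id)=0$, and clearly $s_-^\alpha(R_t\varphi)=t+s_-^\alpha(\varphi)$. By \eqref{eq:bounded}, it follows that $s_-^\alpha$ is finite and continuous.

Suppose that $u=s_-^\alpha(\varphi)$ is not in $\Spec^\alpha(\varphi)$. For small $\varepsilon>0$, the path $R_{-t}\varphi$ with $|t-u|\le\varepsilon$ has no discriminant points. It joins $R_{-u+\varepsilon}\varphi\in Q$ to $R_{-u-\varepsilon}\varphi\notin Q$, which contradicts Lemma \ref{lem:Q}(3). So $s_-^\alpha$ is a spectral selector, and (c) holds.

We have $\Spec^\alpha(\varphi^{-1})=-\Spec^\alpha(\varphi)$. Therefore, if $c$ is a selector, so is $c^*(\varphi)=-c(\varphi^{-1})$. In particular $s_+^\alpha$ is a selector. By \eqref{eq:positive}, $R_{-t}\varphi\in Q$ implies $c(\varphi)>t$, so $s_-^\alpha\le c$. Applying this to $c^*$ gives $c\le s_+^\alpha$. Together with Corollary \ref{cor:monotone}, this proves property 1. Property 2 is the definition of $s_+^\alpha$, and property 3 is Lemma \ref{lem:natural}.
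\end{proof}

\begin{rem}\label{rem:conj}
The lower order selector of \cite{AA} is $c_-^\alpha(\varphi)=\sup\{t:R_t\preceq\varphi\}$. If it is spectral, then \eqref{eq:positive} shows that every element of $Q$ is the endpoint of a positive path from $\id$. Conversely, the latter property gives $c_-^\alpha=s_-^\alpha$. So, for orderable $M$, the conjecture of \cite{AA} on $\G$ says exactly this: every discriminant-positive path starting at $\id$ is homotopic, with fixed ends, to a positive path.
\end{rem}

\section{Proof of Theorem \ref{thm:algebra}}\label{sec:algebra}

In \cite{A25} the group $\G$ acts on one factor of the contact product. We let it act on both.

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
For $a,b\in\G$, the map $\hat a\times\hat b$ preserves the primitive of $\overline{SM}\times SM$, so it descends to a contactomorphism of $G_0$. This defines an action of $\G\times\G$ on $\uLeg(\Delta)$ that preserves $\preceq$, and
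\[
(a,b)\cdot\gr(\varphi)=\gr(b\varphi a^{-1}).
\]
Write $\varphi\trianglelefteq\psi$ when $\gr(\varphi)\preceq\gr(\psi)$. By the formula above, this transitive relation is invariant under both left and right multiplication. It does not depend on $\alpha$, and it is implied by $\varphi\preceq\psi$. Since $\gr(R_t)=R^\beta_t\tD$, we have
\[
C_+^\alpha(\varphi)=\inf\{t:\varphi\trianglelefteq R_t\},\qquad C_-^\alpha(\varphi)=\sup\{t:R_t\trianglelefteq\varphi\}.
\]

If $\varphi\trianglelefteq R_t$ and $\psi\trianglelefteq R_u$, then $\varphi\psi\trianglelefteq R_t\psi\trianglelefteq R_{t+u}$. This gives property 1 for $C_+^\alpha$, and the proof for $C_-^\alpha$ is symmetric. Next, $\varphi\trianglelefteq R_t$ is equivalent to $R_{-t}\trianglelefteq\varphi^{-1}$, which gives property 2. Property 3 is Lemma \ref{lem:natural} for $P=\{\varphi:\id\trianglelefteq\varphi\}$.
\end{proof}

\begin{rem}\label{rem:periodic}
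Let $c$ be one of $C_\pm^\alpha$ or $s_\pm^\alpha$. By property 3, $c$ is invariant under conjugation by strict contactomorphisms, and its sign is invariant under all conjugations. If the Reeb flow is $T$-periodic, then $R_{jT}$ is central for $j\in\Z$. The sign of $c(\varphi)-jT=c(R_{-jT}\varphi)$ is then conjugation invariant, and hence so are $\lceil c/T\rceil$ and $\lfloor c/T\rfloor$. This recovers \cite[Theorem 1.2(2)]{A25}. The other two items of that theorem are weaker than properties 1 and 2 of Theorem \ref{thm:algebra}.
\end{rem}

\section{Proof of the contact big fiber theorems}\label{sec:bft}

As in \cite{EnP,DUZ,A25}, we combine a partition of unity with the fact that a displaced support does not affect the spectrum. We work inside one commutative subgroup of $\G$, where a telescoping sum replaces the triangle inequality.

Fix an $\alpha$-involutive map $f$. For $\mu\in C^\infty(\R^N)$, let $g_\mu\in\G$ be generated by the contact Hamiltonian $\mu\circ f$. Its lift $s\,\mu\circ f$ is a function of $s,sf_1,\dots,sf_N$, which Poisson commute. Therefore $g_{\mu+\nu}=g_\mu g_\nu$, and $g_\mu$ preserves both $\alpha$ and $f$. Moreover $g_\nu$ fixes every point $x$ with $f(x)\notin\supp\,\nu$.

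\begin{lem}\label{lem:telescope}
Let $\chi$ be a real function on the group $\{g_\mu\}$ with $\chi(R_t)=t+\chi(\id)$. Then some $b\in f(M)$ has no open neighborhood $O$ for which
\begin{equation}\label{eq:null}
\sup\{|\chi(g_{\mu+\nu})-\chi(g_\mu)|:\ \mu,\nu\in C^\infty(\R^N),\ \supp\,\nu\subset O\}<\infty .
\end{equation}
\end{lem}

\begin{proof}
Otherwise, cover $f(M)$ by finitely many such sets $O_1,\dots,O_m$, with bounds $D_1,\dots,D_m$. Choose $\nu_i$ supported in $O_i$ with $\sum\nu_i=1$ on $f(M)$. Then $R_t=g_{t\nu_1+\dots+t\nu_m}$. Adding the terms one at a time gives $|t|\le\sum D_i$ for every $t$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bft}(1)]
By Theorem \ref{thm:criterion}, a map $c$ as in the statement exists in both cases. Suppose that the conclusion fails for the fiber over some $b\in f(M)$. By compactness, there are $\theta\in\G$ and an open set $O\ni b$ such that $\hat\theta$ displaces $f^{-1}(O)\times\{1\}$. Let $\supp\,\nu\subset O$.

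If $x$ is a discriminant point of $R_{-u}\theta g_\mu$, then $\hat\theta(g_\mu x,1)=(R_ux,1)$. Since $f(g_\mu x)=f(x)=f(R_ux)$, this forces $f(x)\notin O$. Hence $g_{\mu+t\nu}x=g_\mu x$ for all $t$. As $\mu$ is arbitrary, $\Spec^\alpha(\theta g_{\mu+t\nu})$ does not depend on $t$.

This set is nowhere dense, so $c(\theta g_{\mu+\nu})=c(\theta g_\mu)$. With $C$ as in \eqref{eq:bounded}, Corollary \ref{cor:monotone} gives $|c(g_{\mu+\nu})-c(g_\mu)|\le2C$. Thus \eqref{eq:null} holds near $b$ for $\chi=c$. By Lemma \ref{lem:telescope}, this cannot happen for every $b\in f(M)$.
\end{proof}

Part 2 of Theorem \ref{thm:bft} is the case $k=0$ of the next proposition.

\begin{prop}\label{prop:bftk}
If $\uLeg(\Delta_k)$ is orderable, then $f$ has a fiber $F$ such that no Hamiltonian diffeomorphism of $X_k$ displaces $F\times\{1\}\times Z_k$.
\end{prop}

\begin{proof}
Let $g_\mu$ act on $G_k=X_k\times M$ through the last factor. This action preserves $\beta$. Put $\chi(g_\mu)=\ell_+(g_\mu\tD_k)$, so that $\chi(R_t)=t$.

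Suppose that the conclusion fails for the fiber over some $b\in f(M)$. Then, for some open set $O\ni b$, the set $f^{-1}(O)\times\{1\}\times Z_k$ is displaced by the time-one map $\theta_1$ of a compactly supported Hamiltonian $H_t$. Put
\[
S_t=\int_0^t\big(\lambda_k(X_{H_\tau})-H_\tau\big)\circ\theta_\tau\,d\tau,\qquad
\theta^\sharp_t(y,x)=\big(\theta_t(y),R_{S_t(y)}x\big).
\]
Since $\theta_t^*\lambda_k-\lambda_k=dS_t$, the isotopy $\theta_t^\sharp$ of $G_k$ preserves $\beta$. Its speed at $(y,x)$ is $-H_t(\theta_t(y))$. By \eqref{eq:lip},
\begin{equation}\label{eq:sharp}
|\ell_+(\theta_1^\sharp g_\mu\tD_k)-\chi(g_\mu)|\le\max|H|\qquad\text{for all }\mu .
\end{equation}

The Legendrian $\theta_1^\sharp g_\mu\Delta_k$ meets $R^\beta_u\Delta_k$ exactly when there are $x,x'\in M$ and $z,z'\in Z_k$ with
\[
\theta_1(x,1,z)=(x',1,z'),\qquad R_{S_1(x,1,z)}\,g_\mu x=R_ux' .
\]
The second equation gives $f(x)=f(x')$, and the first then forces $f(x)\notin O$. So, if $\supp\,\nu\subset O$, the spectrum of $\theta_1^\sharp g_{\mu+t\nu}\Delta_k$ does not depend on $t$. The function $t\mapsto\ell_+(\theta_1^\sharp g_{\mu+t\nu}\tD_k)$ is continuous by \eqref{eq:lip} and takes values in this nowhere dense set. It is therefore constant, and \eqref{eq:sharp} gives \eqref{eq:null}. We conclude by Lemma \ref{lem:telescope}.
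\end{proof}

\section{Proof of Theorem \ref{thm:stable}}\label{sec:stable}

A Hamiltonian isotopy of $\overline X\times X$ does not keep the diagonal a graph. We show that its effect can nevertheless be imitated by Hamiltonian diffeomorphisms of $X$ with extra cotangent variables. The variables play the same role as in the composition of generating functions \cite{Cha}.

\begin{prop}\label{prop:transfer}
Let $X$ be a symplectic manifold and $K\subset X$ a compact set. Put $A=X\times T^*\T^k$ and
\[
\Lambda_0=\{((y,z),y):y\in X,\ z\in Z_k\},\qquad K'=(K\times Z_k)\times K .
\]
If a Hamiltonian diffeomorphism of $\overline A\times X$ moves $\Lambda_0$ off $K'$, then $K$ is stably displaceable.
\end{prop}

\begin{proof}
Call a subset $\Lambda\subset A\times X$ \emph{realizable} if there are an integer $m\ge0$, a function $u\in C^\infty(\T^m)$ and a Hamiltonian diffeomorphism $\Psi$ of $A\times T^*\T^m$ such that, for all $a\in A$ and $y\in X$,
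\[
\Psi(\{a\}\times Z_m)\ \text{ meets }\ \{y\}\times Z_k\times\mathrm{graph}(du)\quad\Longrightarrow\quad(a,y)\in\Lambda .
\]
The set $\Lambda_0$ is realizable, with $m=0$ and $\Psi=\id$. If a realizable set misses $K'$, then $\Psi$ followed by the fiberwise translation by $-du$ displaces $K\times Z_k\times Z_m$. So it suffices to find such a set.

For $f\in C_c^\infty(A)$ and $g\in C_c^\infty(X)$, the time-one map of the Hamiltonian $-f(a)g(y)$ on $\overline A\times X$ is
\[
E_{f,g}(a,y)=\big(\phi_f^{\,g(y)}(a),\ \phi_g^{-f(a)}(y)\big).
\]

\textbf{First step:} if $\Lambda$ is realizable, so is $E_{f,g}(\Lambda)$.

Take a Morse function $\kappa$ on the circle with two critical points, such that $\kappa'(w)=\pm(w-w_0)$ near each critical point $w_0$. In $T^*S^1$, let $L$ be the zero section and $L'$ the graph of $d\kappa$. Choose $\mathsf P,\mathsf Q\in C_c^\infty(T^*S^1)$ with $\mathsf P=p$ and $\mathsf Q=w-w_0\mp p$ near each of the two points of $L\cap L'$. Near these points, $(\mathsf Q,\mathsf P)$ are Darboux coordinates in which $L=\{\mathsf P=0\}$ and $L'=\{\mathsf Q=0\}$. The flow of $\mathsf Q$ decreases $\mathsf P$ at unit speed, and the flow of $\mathsf P$ increases $\mathsf Q$ at unit speed.

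By compactness there is $\delta>0$ with the following property. If $\zeta\in L$ and $\phi_{\mathsf P}^{t'}\phi_{\mathsf Q}^{t}(\zeta)\in L'$ with $|t|,|t'|\le\delta$, then the whole broken trajectory lies in one of the two charts. Since $E_{f,g}=(E_{f/j,\,g/j})^{j^2}$ for every integer $j\ge1$, we may assume that $|f|,|g|\le\delta$.

Let $(m,u,\Psi)$ realize $\Lambda$. On $A\times T^*\T^m\times T^*S^1$, put
\[
\Psi'=\phi^1_{g\mathsf P}\circ(\Psi\times\id)\circ\phi^1_{f\mathsf Q},
\]
where $g$ is evaluated on the factor $X$ of $A$. We claim that $(m+1,\,u\oplus\kappa,\,\Psi')$ realizes $E_{f,g}(\Lambda)$.

Suppose that $\Psi'$ sends a point $(a,z,\zeta)$, with $z\in Z_m$ and $\zeta\in L$, into $\{y\}\times Z_k\times\mathrm{graph}(du)\times L'$. The three maps act as follows.
\begin{itemize}
\item The first sends $(a,\zeta)$ to $a_1=\phi_f^{\mathsf Q(\zeta)}(a)$ and $\zeta_1=\phi_{\mathsf Q}^{f(a)}(\zeta)$.
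\item The second sends $(a_1,z)$ to a point whose $X$-component we call $y_1$.
\item The third sends $(y_1,\zeta_1)$ to $y=\phi_g^{\mathsf P(\zeta_1)}(y_1)$ and $\zeta_2=\phi_{\mathsf P}^{g(y_1)}(\zeta_1)$, and leaves the other coordinates unchanged.
\end{itemize}
Hence $\Psi(a_1,z)\in\{y_1\}\times Z_k\times\mathrm{graph}(du)$, and so $(a_1,y_1)\in\Lambda$. By the choice of $\delta$, we may compute in one chart. There, with $q=\mathsf Q(\zeta)$,
\[
\zeta=(q,0),\qquad\zeta_1=(q,-f(a)),\qquad\zeta_2=(q+g(y_1),-f(a)).
\]
The condition $\zeta_2\in L'$ gives $q=-g(y_1)$. As $f(a)=f(a_1)$, we obtain $a=\phi_f^{\,g(y_1)}(a_1)$ and $y=\phi_g^{-f(a_1)}(y_1)$. This says that $(a,y)=E_{f,g}(a_1,y_1)$, which proves the claim.

\textbf{Second step:} some finite composition of maps $E_{f,g}$ moves $\Lambda_0$ off $K'$.

Invert the given diffeomorphism and cut it off. This yields a compactly supported Hamiltonian diffeomorphism $\Xi$ with $\Xi(K')\cap\Lambda_0=\emptyset$. Every compactly supported function on $A\times X$ is a $C^2$-limit of finite sums of products $f(a)g(y)$, with supports in a fixed compact set. (Use a partition of unity and Fourier series in product charts.) Subdivide time, approximate the Hamiltonian of $\Xi$ in this way, and apply the Lie--Trotter formula. We find that $\Xi$ is a uniform limit of finite compositions of maps $E_{f,g}$.

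Since $K'$ is compact and $\Lambda_0$ is closed, one of these compositions $\Xi'$ still satisfies $\Xi'(K')\cap\Lambda_0=\emptyset$. Now $E_{f,g}^{-1}=E_{-f,g}$, so $\Xi'^{-1}(\Lambda_0)$ is realizable by the first step. It misses $K'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Assume (b), and let $f$ be $\alpha$-involutive. Let $B_k$ be the set of $b\in f(M)$ such that $f^{-1}(b)\times\{1\}\times Z_k$ is not displaceable in $X_k$. These sets are compact and decrease with $k$. They are non-empty by Proposition \ref{prop:bftk}. A point of their intersection gives the fiber required in (c).

The implication (c)$\Rightarrow$(a) follows by taking $f$ constant.

Suppose finally that (b) fails for some $k$, and take $\Phi_{\sigma,\tau}$ from Lemma \ref{lem:loop} for the Legendrian $\Delta_k\subset G_k$. Lift this family to the symplectization $\overline{X_k}\times SM$, whose primitive we call $\Theta$. As in \cite{EP}, suspend it to $\overline{T^*S^1}\times\overline{X_k}\times SM=\overline{X_{k+1}}\times SM$ by
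\[
(\tau,r,\zeta)\longmapsto\Big(\tau,\ r+\Theta\big(\partial_\tau\hat\Phi_{\sigma,\tau}(\zeta)\big),\ \hat\Phi_{\sigma,\tau}(\zeta)\Big).
\]
For $\sigma\in[0,1]$, these maps form an isotopy that starts at the identity and preserves $\Theta-r\,d\tau$. The isotopy is therefore Hamiltonian. At $\sigma=1$ it moves the cone over $\Delta_{k+1}$ into $\{r>0\}$.

This cone is the set $\Lambda_0$ of Proposition \ref{prop:transfer} for $X=SM$, with $k+1$ in place of $k$. For every compact $K\subset SM$, the corresponding set $K'$ lies in $\{r=0\}$. So every such $K$ is stably displaceable, and (a) fails.
\end{proof}

\section{Proof of Theorem \ref{thm:lens}}\label{sec:lens}

We use the fact that lens spaces, with any weights, are orderable. This goes back to Milin and Sandon \cite{Mil,San11}. It also follows from Theorem \ref{thm:criterion} and the selectors of \cite[Theorem 1.1]{AAS}. We apply it to a lens space of higher dimension, in which the complement of the diagonal is contracted by a linear flow. Contractions of this kind were used in \cite{EKP,CM,HS}.

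\begin{proof}[Proof of Theorem \ref{thm:lens}]
Let $V=\C^{n+1}$, with primitive $\sum(x_j\,dy_j-y_j\,dx_j)$, and let $M=S^{2n+1}/\Gamma$. Choose $\gamma\neq1$ in $\Gamma$, and let $\Z_m$ be the group generated by $(\bar\gamma,\gamma)$ acting on $V\times V$. It acts freely on the unit sphere, so the quotient $Y$ of that sphere is a lens space.

Conjugating the first coordinate identifies $\overline V\times V$ with $V\times V$. The open subset of $Y$ where both coordinates are non-zero then becomes a finite cover of the contact product $G_0$ of $M$. Under this covering, the Legendrian defined by the $\Z_m$-invariant Lagrangian subspace
\[
E=\{(\bar z,z):z\in V\}
\]
maps onto $\Delta$. We view contact isotopies of $Y$ as equivariant homogeneous Hamiltonian isotopies of $(V\times V)\setminus\{0\}$. Their Hamiltonians are homogeneous of degree $2$. The Reeb flow $R_t=e^{it}$ has Hamiltonian $|\zeta|^2$.

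Suppose that $M$ is not strongly orderable. Lift the family of Lemma \ref{lem:loop} to the finite cover, and extend it by the identity to $Y$. Then $\eta_\tau=\Phi_{1,\tau}^{-1}\Phi_{1,0}$ is a contractible loop in $\Cont(Y)$ based at the identity. Its Hamiltonian $K_\tau$ is negative on $E\setminus\{0\}$.

For an integer $j\geq1$, the loop $\rho_\tau=\eta_{j\tau}R_{2\pi\tau}$ is homotopic to $(R_{2\pi\tau})$. Its Hamiltonian is
\[
H_\tau(\zeta)=jK_{j\tau}(\zeta)+2\pi\,|\eta_{j\tau}^{-1}(\zeta)|^2 .
\]
The second term is bounded on the unit sphere independently of $j$. Fix $j$ so large that $H_\tau<0$ on $E\setminus\{0\}$ for all $\tau$.

Write $\zeta=u+v$ in the orthogonal splitting $V\times V=E\oplus iE$. By compactness, $H_\tau\le0$ on some cone $\{|v|\le\delta|u|\}$. Outside this cone, $|\zeta|^2$ is bounded by a multiple of $|v|^2$. Hence there is $C>0$ with
\[
H_\tau(u+v)\le C|v|^2\qquad\text{for all }\tau,u,v .
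\]

The maps $N_r(u+v)=e^{-r}u+e^{r}v$ are linear, symplectic and $\Z_m$-equivariant, so they define a contact isotopy of $Y$. The loop $\rho'_\tau=N_r\rho_\tau N_r^{-1}$ is again homotopic to $(R_{2\pi\tau})$. For large $r$, its Hamiltonian satisfies
\[
H_\tau(e^ru+e^{-r}v)\le Ce^{-2r}|v|^2<2\pi|\zeta|^2 .
\]
So $(\rho'_\tau)^{-1}R_{2\pi\tau}$ is a contractible positive loop in $\Cont(Y)$. This contradicts the orderability of $Y$.
\end{proof}

\end{document}
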